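\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\best}{\mathit{best}}
\newcommand{\nxt}{\mathit{next}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\begin{document}

\title{Average-case shortest paths in sublinear time\\ on every graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Shortest paths can be found in sublinear time when the edge weights are random. We show that a random \emph{target} is enough. Consider \emph{any} directed graph with $n$ vertices, $m$ edges and non-negative real weights. Given $O(m)$ precomputed words, a shortest path from any source to a random target can be found in $O(n\log n)$ expected time. With nothing precomputed, $k$ queries whose targets come in random order can be answered in $O(m\sqrt{k}+kn\log n)$ expected time. On dense graphs, a smaller power of $k$ would give a truly subcubic algorithm for triangle detection. For sparse graphs, we use the thin matrix products of Alman and Vassilevska Williams to answer $k\le n$ such queries in $\tO(mk^{1-\eps})$ expected time, where $\eps=10^{-6}$. In particular, $n$ queries in a graph with $O(n)$ edges take truly subquadratic time, which is conjectured to be impossible for worst-case queries. As a consequence, we get faster algorithms, with no assumption of randomness, for estimating the distribution of distances and the betweenness of all vertices.
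\end{abstract}

\section{Introduction}

\subsection{Shortest paths}

A \emph{shortest path query} in a directed graph with non-negative weights names a source~$s$ and a target~$t$, and asks for a shortest path from $s$ to~$t$. Dijkstra's algorithm \cite{Dij59} with Fibonacci heaps \cite{FT87} answers a query in $O(m+n\log n)$ time, where $n$ is the number of vertices and $m$ is the number of edges. Duan \emph{et al.} \cite{DMM25,DMSY26} lowered the logarithmic overhead on sparse graphs.

To answer $k$ queries, one may repeat the search $k$ times, at a cost of roughly $km$. One may also compute all $n^2$ distances. Following the breakthrough of Alman and Vassilevska Williams \cite{AV26}, this takes $O(n^{2.993})$ time for real weights \cite{EZ26}. The question that interests us is whether a typical query can be answered in \emph{sublinear} time, without paying for all distances in advance.

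\subsection{Average case results}

The answer is positive when the graph is complete and its weights are random. Spira \cite{Spi73} introduced the \emph{end-point independent} model, in which each vertex hands out an arbitrary list of weights to its outgoing edges in random order. In this model, sorted adjacency lists allow a whole tree of shortest paths to be found in $O(n\log n)$ expected time, as shown by Moffat and Takaoka \cite{MT87}. For independent exponential weights, Luby and Ragde \cite{LR89} answer one query in $O(\sqrt n\log n)$ expected time, and Peres \emph{et al.} \cite{PSSZ13} find all distances in $O(n^2)$ expected time. Wilson and Zwick \cite{WZ14} find a tree of shortest paths in $O(n)$ time by scanning sorted lists both forward and backward.

All these results depend on the randomness of the weights. Wilson and Zwick express the hope that such savings carry over to more realistic inputs. We show that, for source-target queries, one can drop \emph{every} assumption about the graph and its weights if the targets are random.

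\subsection{A new algorithm for random targets}

Let the target be drawn from an arbitrary distribution from which we can sample. We show that, after $r\le n$ runs of Dijkstra's algorithm and with $O(rn)$ additional space, a query from any source takes
\[ O(m/r+n\log n) \]
expected time (Theorem~\ref{T-single}). Linear space therefore gives $O(n\log n)$ time per query on every graph. The same algorithm answers $k$ queries from scratch in
\[ O(m\sqrt{k}+kn\log n) \]
expected time (Theorem~\ref{T-many}). When $m\ge n\sqrt k\log n$, this is the cost of $\sqrt k$ runs of Dijkstra's algorithm. For example, $n$ queries in a dense graph take $O(n^{2.5})$ time. We also show that $k$ random queries are essentially as hard as a worst-case $\sqrt k\times\sqrt k$ table of distances (Theorem~\ref{T-lower}).

The algorithm searches backward from the target, guided by lower bounds obtained from $r$ random \emph{landmarks}. It consults the landmarks lazily. On average, it looks at only $O(\log r)$ of them per vertex.

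\subsection{A new algorithm for sparse graphs}

When $m=O(n)$, the bounds above are no better than Dijkstra's. There is a simple reason. With $r$ landmarks the search shrinks by a factor of~$r$, but each vertex that remains in it has to consult all $r$ landmarks. The two effects cancel for every value of $r$.

The more technical part of the paper breaks this tie. We find the best of the $r$ landmarks for a vertex in time polynomially smaller than $r$. The tables that make this possible are built in time polynomially smaller than the number of source-vertex pairs that they serve. As a result, $k\le n$ queries can be answered, on every graph, in
\[ \tO(mk^{1-\eps}),\qquad \eps=10^{-6}, \]
expected time (Theorem~\ref{T-sparse}). Here $\tO$ hides powers of $\log n$. The amortized time per query is thus truly sublinear, at every density, as soon as $k=n^{\Omega(1)}$. The value of $\eps$ is tiny, and this second algorithm is of theoretical interest only.

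\subsection{On the probabilistic model}\label{S-model}

We move Spira's assumption from the edges to the queries. An adversary chooses the graph, its weights, a list of $k$ sources and a list of $k$ targets, with repetitions allowed. The targets are then assigned to the sources by a uniformly random permutation. We call such queries \emph{end-point independent}. Targets drawn independently from one unknown distribution are a special case. Our algorithms never err; randomness affects only their running time.

Some assumption on the queries appears to be necessary (see Remark~\ref{R-worst}). Algorithms that sample their own queries satisfy ours automatically. This gives the worst-case results of Section~\ref{S-apps}, where the $\tO(m/\eta^2)$ cost of estimating distance statistics to within~$\eta$ drops to $\tO(m/\eta+n/\eta^2)$.

Our algorithms find single paths rather than whole trees. They do not settle the question of Wilson and Zwick about trees and all-pairs distances under end-point independent \emph{weights}.

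\subsection{Related results}

Searching with lower bounds is the $A^*$ method of Hart, Nilsson and Raphael \cite{HNR68}. Landmarks are due to Goldberg and Harrelson \cite{GH05}, and lazy evaluation of bounds is a known heuristic (see Tolpin \emph{et al.} \cite{TBS13}).

The work closest to ours is that of Eden, Indyk and Xu \cite{EIX22}. They show that, with $r$ landmarks, $A^*$ scans on average about $n/r$ vertices besides those on the path. They assume either favorable tie-breaking or suitably unique shortest paths. The sampling argument behind Lemma~\ref{L-prob}, and the idea of using the landmarks' trees to deal with ties, should be credited to them. They count scanned vertices rather than time. Counting edges in their argument, and charging for the bounds, would give $\tO(m/r+nr)$ time per query, which is never below~$\sqrt{mn}$. We handle arbitrary directed graphs and ties, reduce the term $nr$ to $n\log n$, and then go below~$n$.

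The data structure of Section~\ref{S-inner} is that of Alman and Vassilevska Williams \cite{AV26}, which builds on Sch\"onhage \cite{Sch81} and Coppersmith \cite{Cop82}. We need it with different parameters, so we include a proof. Our reduction to it uses Fredman's trick \cite{Fre76} and Matou\v{s}ek's bucketing \cite{Mat91}, a combination developed by Chan, Vassilevska Williams and Xu \cite{CVX23}. For worst-case queries, Dalirrooyfard \emph{et al.} \cite{DJVW22} give approximation algorithms and conditional lower bounds.

\subsection{Organization of paper}

Section~\ref{S-prelim} makes the weights generic and reviews landmarks. Section~\ref{S-verify} introduces the main idea through the easier task of checking a claimed distance. Section~\ref{S-alg} presents the algorithm, and Section~\ref{S-random} analyzes it for random targets. Sparse graphs are treated in Section~\ref{S-sparse}, and the applications in Section~\ref{S-apps}. Section~\ref{S-inner} supplies the data structure needed for sparse graphs. Section~\ref{S-lower} contains the lower bound, and Section~\ref{S-concl} lists open problems.

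\section{Generic weights and landmarks}\label{S-prelim}

The input is a simple directed graph $G=(V,E)$ with $n\ge4$ vertices, $m\ge n$ edges and weights $c(e)\ge0$. Weights are only added, subtracted and compared. Operations on $O(\log n)$-bit integers take constant time.

\subsection{Generic weights}

We first add a directed cycle through all the vertices. For each edge $e$ we choose an independent uniform integer $\xi(e)\in\{1,\dots,n^{10}\}$. An original edge gets the weight $(0,c(e),\xi(e))$, and an added edge gets the weight $(1,0,\xi(e))$. Triples are added componentwise and compared lexicographically. A target is reachable in the original graph exactly when the first component of its new distance is~$0$. In that case, a new shortest path is also an original one.

From now on $G$, $m$ and $c$ refer to the new graph. It is strongly connected, its weights are positive, and $m\le2n^2$. We write $d(u,v)$ for the distance from $u$ to $v$.

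\begin{definition}[Generic weights]
The weights are \emph{generic} if the following hold.
\begin{itemize}
\item[(G1)] For all $u,v$ there is a unique shortest path $P(u,v)$ from $u$ to $v$.
\item[(G2)] If $d(s,t)+d(v,h)=d(s,h)+d(v,t)$, then $P(s,h)$ and $P(v,t)$ share a vertex.
\end{itemize}
\end{definition}

\begin{lemma}\label{L-generic}
The weights are generic with probability at least $1-12n^{-4}$.
\end{lemma}

\begin{proof}
We use the isolation argument of \cite{MVV87,KS01}. Fix a family of vectors $f\in\{0,1,2\}^E$, and let the weight of $f$ be $\sum_e f_e\,c(e)$. We claim that the minimum weight is attained by two different vectors with probability at most $3m/n^{10}$. Discard the vectors that are not minimal in the first two components, which do not depend on $\xi$. Fix an edge $e$ and all values of $\xi$ other than $\xi(e)$. The least third component among the vectors with $f_e=i$, if there are any, has the form $a_i+i\,\xi(e)$. If two minimizers differ at~$e$, then two of these three expressions are equal. This happens for at most three values of $\xi(e)$. Summing over $e$ proves the claim.

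Identify a simple path with its incidence vector. For each pair $u,v$, apply the claim to the simple paths from $u$ to $v$. For each quadruple $s,t,v,h$, apply it to the family that contains all sums of an $s$--$t$ path and a $v$--$h$ path, and all sums of an $s$--$h$ path and a $v$--$t$ path. There are at most $2n^4$ families, so all have unique minimizers except with probability $12n^{-4}$.

Then (G1) holds. Under the hypothesis of (G2), the vectors $P(s,t)+P(v,h)$ and $P(s,h)+P(v,t)$ are both minimizers, and hence are equal. So $P(s,t)$ uses only edges of $P(s,h)$ and $P(v,t)$. It starts on the first of these paths and ends on the second, so the two paths meet.
\end{proof}

\subsection{Landmarks}

Fix a source $s$. The \emph{bound} that a vertex $h$ gives for a vertex $v$ is
\[ b(h,v)=d(s,h)-d(v,h). \]
Note that $b(h,s)=0$. The triangle inequality gives
\begin{align}
b(h,v)&\le d(s,v),\label{E-lower}\\
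b(h,y)&\le b(h,x)+d(x,y).\label{E-feasible}
\end{align}
Equality holds in \eqref{E-lower} if and only if $v$ lies on a shortest path from $s$ to $h$.

Let $h_1,\dots,h_r$ be a list of $r\le n$ vertices, called \emph{landmarks}. For each landmark $h$ we run Dijkstra's algorithm on the reversed graph. We store all distances to $h$, a tree $T_h$ of shortest paths into~$h$, and the preorder and postorder numbers of $T_h$. This takes $O(r(m+n\log n))$ time and $O(rn)$ space. For any source $s$, we can then compute $b(h,v)$ in constant time. We can also test in constant time whether $v$ lies on the path from $s$ to $h$ in $T_h$.

\section{Verifying a distance}\label{S-verify}

Suppose that we are told the value of $d(s,t)$, and wish to confirm that no shorter path exists. We search backward from $t$. On arriving at a vertex $v$, we try the landmarks one at a time. We may drop $v$ as soon as some landmark $h$ satisfies $b(h,v)+d(v,t)\ge d(s,t)$, since by \eqref{E-lower} no path through $v$ is then shorter than $d(s,t)$.

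This condition can be written as $b(h,v)\ge b(t,v)$. So $v$ survives only while the target, viewed as one more landmark, is better than all the landmarks tried so far. In analogy with the pertinent edges of \cite{WZ14}, we make the following definition.

\begin{definition}[Pertinent vertices]
A vertex $v$ is \emph{$j$-pertinent} for the query $(s,t)$ if $b(t,v)>b(h_i,v)$ for all $1\le i\le j$.
\end{definition}

If the target and the landmarks come from the same distribution, a vertex is $j$-pertinent with probability at most $1/(j+1)$. The verification therefore tries $O(\log r)$ landmarks per vertex and scans $O(m/r)$ edges, on average.

Two obstacles arise when we want to \emph{find} the path. The distance $d(s,t)$ is not known. Also, vertices with $b(h,v)=b(t,v)$ cannot simply be dropped, as they may lie on the path. The next section deals with both.

\section{The lazy landmark algorithm}\label{S-alg}

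\subsection{Description of the algorithm}

For every vertex $v$ reached by the search, the algorithm keeps the following.
\begin{itemize}
\item The weight $D[v]$ of the best path from $v$ to $t$ found so far, and its first edge $\nxt[v]$.
\item The number $j[v]\ge1$ of landmarks that $v$ has \emph{consulted}. These are $h_1,\dots,h_{j[v]}$.
\item A landmark $\best[v]$ that gives the largest bound for $v$ among those consulted.
\end{itemize}
The \emph{key} of $v$ is $D[v]+b(\best[v],v)$. We say that $v$ is \emph{anchored} if it lies on the path from $s$ to $\best[v]$ in $T_{\best[v]}$. In that case $b(\best[v],v)=d(s,v)$. The source is anchored as soon as it is reached.

Vertices that have been reached but not scanned are held in a Fibonacci heap $Q$. Pseudo-code is given in Figure~\ref{F-alg}. The call $\texttt{consult}(v,j)$ looks at the landmarks $h_{j[v]+1},\dots,h_j$, updates $\best[v]$, and sets $j[v]=j$.

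\begin{figure}[ht]
\begin{center}
\fbox{\begin{minipage}{0.9\textwidth}
\begin{tabbing}
\quad\=\quad\=\quad\=\quad\=\quad\=\kill
$\texttt{reach}(v)$:\\
\> $D[v]\gets\infty$; \ $j[v]\gets0$; \ $\texttt{consult}(v,1)$; \ insert $v$ into $Q$\\[6pt]
$\texttt{query}(s,t)$:\\
\> $Q\gets\varnothing$; \ $\texttt{reach}(t)$; \ $D[t]\gets0$, updating the key of $t$\\
\> \textbf{repeat}\\
\>\> $v\gets\texttt{extract-min}(Q)$\\
\>\> \textbf{if} $v$ is anchored \textbf{then return} the key of $v$\\
\>\> \textbf{else if} $j[v]<r$ \textbf{then}\\
\>\>\> $\texttt{consult}(v,\min\{2j[v],r\})$; \ insert $v$ into $Q$\\
\>\> \textbf{else} \quad // scan $v$\\
\>\>\> \textbf{for each} edge $(u,v)$ \textbf{do}\\
\>\>\>\> \textbf{if} $u$ has not been reached \textbf{then} $\texttt{reach}(u)$\\
\>\>\>\> \textbf{if} $c(u,v)+D[v]<D[u]$ \textbf{then}\\
\>\>\>\>\> $D[u]\gets c(u,v)+D[v]$; \ $\nxt[u]\gets(u,v)$; \ update the key of $u$
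\end{tabbing}
\end{minipage}}
\end{center}
\caption{The lazy landmark algorithm.}\label{F-alg}
\end{figure}

If the algorithm stops at $v$, the path that it reports goes from $s$ to $v$ in $T_{\best[v]}$ and then follows the $\nxt$ edges to $t$. It can be listed in $O(n)$ time. Its \emph{compact form} names the tree and the vertex $v$, and lists only the second part. The vertices after $v$ on that part have all been scanned, so producing the compact form takes no longer than the search.

\subsection{Correctness of the algorithm}

Let $\pi(v)=\max_{i\le r}b(h_i,v)$. The key of $v$ is at most $D[v]+\pi(v)$, with equality when $j[v]=r$.

\begin{lemma}\label{L-invariant}
Every scanned vertex $v$ has $D[v]=d(v,t)$. At the start of each iteration, for every unscanned vertex $x$, the heap contains a vertex whose key is at most $d(x,t)+\pi(x)$.
\end{lemma}

\begin{proof}
We use induction on the iterations. Assume that the first claim holds for the vertices scanned so far. Take a shortest path from $x$ to $t$, and let $y$ be its last unscanned vertex. Either $y=t$, or the vertex after $y$ has been scanned. In both cases $y\in Q$ and $D[y]=d(y,t)$. By~\eqref{E-feasible}, the key of $y$ is at most
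\[ d(y,t)+\pi(y)\le d(y,t)+d(x,y)+\pi(x)=d(x,t)+\pi(x). \]
If the iteration scans $v$, then $v$ has the smallest key, and this key is $D[v]+\pi(v)$. Taking $x=v$ gives $D[v]\le d(v,t)$, and hence equality.
\end{proof}

In particular, a scanned vertex never changes and never returns to the heap. The source is never scanned, and $\pi(s)=0$. So the heap is non-empty at the start of each iteration, and
\begin{equation}\label{E-key}
\text{every extracted key is at most } d(s,t).
\end{equation}

\begin{theorem}\label{T-correct}
For any landmarks, and whether or not the weights are generic, the algorithm returns $d(s,t)$ and a shortest path. It takes $O(n^2)$ time in the worst case.
\end{theorem}

\begin{proof}
Each iteration other than the last increases some $j[v]$ or scans a vertex. So there are $O(n\log n)$ iterations, and the total time is $O(m+nr+n\log^2n)=O(n^2)$. The last vertex $v$ is anchored, so its key is $d(s,v)+D[v]$, which is the weight of the reported path. By \eqref{E-key}, that path is shortest.
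\end{proof}

\subsection{Complexity of the algorithm}

The next lemma says that finding the path costs no more than the verification in Section~\ref{S-verify}.

\begin{lemma}\label{L-pertinent}
Suppose that the weights are generic. If $v$ is extracted when $j[v]=j$, and $v$ is not anchored, then $v$ is $j$-pertinent.
\end{lemma}

\begin{proof}
Let $h=h_i$ with $i\le j$. By \eqref{E-key},
\[ b(h,v)\le d(s,t)-D[v]\le d(s,t)-d(v,t)=b(t,v). \]
Suppose that $b(h,v)=b(t,v)$. Then $D[v]=d(v,t)$. By (G1), the $\nxt$ edges from $v$ trace $P(v,t)$, so every vertex of $P(v,t)$ other than $v$ has been scanned. Thus all vertices of $P(v,t)$ have consulted~$h$, and none of them is anchored.

The equality $b(h,v)=b(t,v)$ is the hypothesis of (G2). So some vertex $x$ of $P(v,t)$ lies on $P(s,h)$, and $b(h,x)=d(s,x)$. As $x$ has consulted $h$, \eqref{E-lower} gives $b(\best[x],x)=d(s,x)$. Hence $x$ lies on a shortest path from $s$ to $\best[x]$, which by (G1) is the path in $T_{\best[x]}$. So $x$ is anchored, a contradiction.
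\end{proof}

\begin{theorem}\label{T-time}
Let $J$ consist of $r$ and the powers of two below $r$. Let $N_j$ be the number of $j$-pertinent vertices, and let $M$ be the number of edges that enter $r$-pertinent vertices. If the weights are generic, the algorithm takes time
\[ O\Bigl(n+M+\sum_{j\in J}(j+\log n)N_j\Bigr). \]
\end{theorem}

\begin{proof}
Initialization, all calls to \texttt{reach}, and the last iteration take $O(n)$ time. A vertex $v$ is extracted at most once for each value $j[v]=j\in J$. By Lemma~\ref{L-pertinent}, it is then $j$-pertinent, unless the algorithm stops. The extraction and the ensuing consultation cost $O(j+\log n)$. Only $r$-pertinent vertices are scanned, and each scanned edge costs constant amortized time.
\end{proof}

\section{Performance with random targets}\label{S-random}

Let $\mu$ be a distribution on $V$. We draw the landmarks independently from $\mu$. The target is drawn from $\mu$ as well, independently of the landmarks and of $\xi$.

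\begin{lemma}\label{L-prob}
For fixed weights and fixed $s$ and $v$, the probability that $v$ is $j$-pertinent is at most $1/(j+1)$.
\end{lemma}

\begin{proof}
The values $b(t,v),b(h_1,v),\dots,b(h_j,v)$ are independent and identically distributed. At most one of them is strictly larger than all the others.
\end{proof}

\begin{theorem}\label{T-single}
Let $1\le r\le n$. Given $r$ samples from $\mu$, any graph can be preprocessed in $O(r(m+n\log n))$ time, using $O(rn)$ additional space, so that a shortest path from any fixed source to a target drawn from $\mu$ is found in $O(m/r+n\log n)$ expected time. In particular, $O(m)$ space suffices for $O(n\log n)$ expected time.
\end{theorem}

\begin{proof}
Fix generic weights. By Lemma~\ref{L-prob}, the expectation of $N_j$ is at most $n/(j+1)$, and that of $M$ is at most $m/(r+1)$. As $|J|=O(\log n)$ and $\sum_{j\in J}1/j=O(1)$, the bound of Theorem~\ref{T-time} has expectation $O(m/r+n\log n)$. By Lemma~\ref{L-generic} and Theorem~\ref{T-correct}, non-generic weights contribute $o(1)$. For the last claim, take $r=\lceil m/(n\log_2 n)\rceil$.
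\end{proof}

\begin{theorem}\label{T-many}
In any graph, $k\le n^2$ end-point independent queries can be answered in $O(m\sqrt k+kn\log n)$ expected time.
\end{theorem}

\begin{proof}
Let $\mu$ be the distribution of a uniformly random entry of the list of targets. It does not depend on the order of the list. So the algorithm can sample from $\mu$, and the samples are independent of the random permutation. The target of each query has distribution $\mu$. Apply Theorem~\ref{T-single} with $r=\lceil\sqrt k\,\rceil$, and add the expected times of the $k$ queries.
\end{proof}

\section{Performance on sparse graphs}\label{S-sparse}

We now assume that a list of $k\le n$ sources is known in advance. Let $z$ be the largest power of two with $z^{2\cdot10^6}\le k$. Then $z^2>k^\eps/4$, where $\eps=10^{-6}$. Our goal is $\tO(m/z^2)$ time per query. If $z=1$, Dijkstra's algorithm achieves this, so assume that $z\ge2$. We use the following theorem, which is proved in Section~\ref{S-inner}.

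\begin{theorem}\label{T-inner}
Let $z\ge2$ be a power of two, and let $z^{2\cdot10^6}\le k\le n$. Given $0/1$ vectors $\bx_1,\dots,\bx_k$ and $\by_1,\dots,\by_n$ of dimension $z^{140}$, we can build in $\tO(kn/z^{52})$ time a data structure that returns any inner product $\langle\bx_i,\by_j\rangle$ in $\tO(z^{42})$ time.
\end{theorem}

It is essential that the factor $z^{52}$ saved in the construction is larger than the query time $z^{42}$. This lets us build many such structures. We set
\[ r=z^{48},\qquad \sigma=z^{46},\qquad g=z^{44},\qquad q=z^{92}. \]
As before, the $r$ landmarks are drawn independently from $\mu$. We split the indices $1,\dots,r$ into $z^4$ \emph{groups} of size $g$.

\subsection{Finding the best landmark}

For a source $s$ and a vertex $v$, the \emph{pivot} is an index $p\le\sigma$ that maximizes $b(h_p,v)$ over the first $\sigma$ landmarks. We say that an index $i$ \emph{beats} $p$ if $b(h_i,v)>b(h_p,v)$. Few indices beat the pivot. We shall use inner products to locate the groups that may contain them.

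For each $p\le\sigma$ and $i\le r$, let
\[ \alpha_{p,i}(s)=d(s,h_i)-d(s,h_p),\qquad \beta_{p,i}(v)=d(v,h_i)-d(v,h_p). \]
Then $i$ beats $p$ if and only if $\alpha_{p,i}(s)>\beta_{p,i}(v)$.

Fix $p$ and $i$, and omit them from the notation. Sort the $m$ values $\beta(u)$, one for the tail $u$ of each edge. For $1\le a\le q$, let $\theta_a$ be the value in position $1+\lfloor(a-1)m/q\rfloor$, and let $\theta_{q+1}=\infty$. For each $a$, at most $m/q$ of the values lie strictly between $\theta_a$ and $\theta_{a+1}$. Every vertex $v$ is the tail of some edge, so there is a largest index $a(v)\le q$ with $\theta_{a(v)}\le\beta(v)$.

We say that $i$ is \emph{flagged} for $(s,v,p)$ if $\alpha(s)>\theta_{a(v)}$. An index that beats $p$ is flagged. A flagged index that does not beat $p$ is \emph{falsely flagged}.

\begin{lemma}\label{L-false}
Let $F(s,u)$ be the number of falsely flagged indices for $s$, $u$ and their pivot. For every source $s$,
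\[ \sum_{(u,v)\in E}F(s,u)\le mz^2. \]
\end{lemma}

\begin{proof}
Fix $s$, $p$ and $i$. If $i$ is falsely flagged for $(s,u,p)$, then
\[ \theta_{a(u)}<\alpha(s)\le\beta(u)<\theta_{a(u)+1}. \]
These inequalities determine $a(u)$ from $\alpha(s)$, and place $\beta(u)$ strictly between two consecutive thresholds. So they hold for the tails of at most $m/q$ edges. The pivot depends on $u$, so we sum over all $p$ as well as all $i$. This gives $\sigma rm/q=mz^2$.
\end{proof}

For each $p\le\sigma$ and each group $B$, we define vectors whose coordinates are the pairs $(i,a)$ with $i\in B$ and $1\le a\le q$. Using the thresholds that belong to $p$ and $i$, we set
\[ \bx_s[i,a]=1\iff\alpha(s)>\theta_a,\qquad \by_v[i,a]=1\iff a=a(v). \]
Then $\langle\bx_s,\by_v\rangle$ is the number of indices in $B$ that are flagged for $(s,v,p)$. The dimension is $gq=z^{136}$. We pad the vectors with zeros and apply Theorem~\ref{T-inner}, with one vector $\bx_s$ for each of the $k$ sources and one vector $\by_v$ for each vertex.

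\begin{lemma}\label{L-best}
The preprocessing takes $\tO(km/z^2)$ time. Afterwards, for a listed source $s$ and a vertex $v$, a best landmark among all $r$ can be found in $\tO(\sigma+gf)$ time, where $f$ is the number of indices flagged for $s$, $v$ and their pivot.
\end{lemma}

\begin{proof}
The landmark trees and the thresholds take $\tO(\sigma rm)=\tO(mz^{94})$ time. There are $\sigma z^4=z^{50}$ data structures. Writing down their vectors takes $\tO(nz^{190})$ time, and building them takes $\tO(kn/z^2)$ time. All three bounds are $\tO(km/z^2)$.

Given $s$ and $v$, we find the pivot $p$ in $O(\sigma)$ time. We ask for one inner product per group, in $\tO(z^4\cdot z^{42})=\tO(\sigma)$ time in all. We then evaluate every landmark in each group with a non-zero inner product. There are at most $f$ such groups, and they contain every index that beats $p$.
\end{proof}

We make one change to the algorithm of Figure~\ref{F-alg}. When a vertex $v$ is reached, we compute $\best[v]$ by Lemma~\ref{L-best} and set $j[v]=r$ at once. The proofs of Lemmas~\ref{L-invariant} and~\ref{L-pertinent}, and of correctness, are unaffected. The arrays are initialized once, and after each query only the entries that were used are reset.

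\subsection{Analysis}

The time needed to find a best landmark depends on the landmarks. We therefore need a version of Lemma~\ref{L-prob} that holds once they are fixed.

\begin{lemma}\label{L-whp}
Fix the weights. With probability at least $1-2n^{-8}$ over the landmarks, the following hold for all $s$ and $v$.
\begin{itemize}
\item[$(i)$] The targets for which $v$ is $r$-pertinent have $\mu$-measure at most $10\ln n/r$.
\item[$(ii)$] At most $10z^2\ln n$ indices beat the pivot.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $s$ and $v$. It suffices to show that each claim fails with probability at most $n^{-10}$.

$(i)$. We may assume that $10\ln n/r<1$. List the vertices $h$ in non-increasing order of $b(h,v)$, and take the shortest prefix of measure at least $10\ln n/r$. All the landmarks miss this prefix with probability at most $(1-10\ln n/r)^r\le n^{-10}$. If some landmark is in the prefix, then every target for which $v$ is $r$-pertinent comes strictly before it. These targets lie in a shorter prefix, whose measure is less than $10\ln n/r$.

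$(ii)$. List the indices $1,\dots,r$ in non-increasing order of $b(h_i,v)$, breaking ties at random. By symmetry, this is a uniformly random permutation. Let $\ell=\lceil10z^2\ln n\rceil$, and assume that $\ell\le r$, as otherwise there is nothing to prove. The first $\ell$ positions contain no index $i\le\sigma$ with probability at most $(1-\sigma/r)^\ell\le n^{-10}$. If they do contain one, then at most $\ell-1$ indices beat the pivot.
\end{proof}

\begin{theorem}\label{T-sparse}
Let $\eps=10^{-6}$. Given any graph, any $k\le n$ sources, and samples from a distribution $\mu$, we can spend $\tO(mk^{1-\eps})$ time on preprocessing, after which a query from any fixed listed source to a target drawn from $\mu$ takes $\tO(m/k^\eps)$ expected time. In particular, $k$ end-point independent queries can be answered in $\tO(mk^{1-\eps})$ expected time. The answers are exact, and the paths are returned in compact form.
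\end{theorem}

\begin{proof}
The preprocessing time is given by Lemma~\ref{L-best}. Fix generic weights and landmarks that satisfy Lemma~\ref{L-whp}, and fix a source $s$. Let $C(u)$ be the time needed to find a best landmark for $u$, plus $\log n$ for heap operations. As $gz^2=\sigma$, Lemmas~\ref{L-best} and~\ref{L-whp}$(ii)$ give
\[ C(u)=\tO\bigl(\sigma+gF(s,u)\bigr). \]
By Lemma~\ref{L-false},
\[ \sum_{(u,v)\in E}C(u)=\tO(m\sigma+gmz^2)=\tO(m\sigma). \]

A best landmark for $t$ itself can be found directly in $O(r)$ time. By Lemma~\ref{L-pertinent}, every other vertex reached by the search is the tail of an edge that enters an $r$-pertinent vertex. So the query takes time
\[ O\Bigl(r+\log n+\sum_{\substack{(u,v)\in E\\ v\ r\text{-pertinent}}}C(u)\Bigr). \]
The values $C(u)$ do not depend on $t$. By Lemma~\ref{L-whp}$(i)$, the expectation over $t$ is
\[ \tO(r+m\sigma/r)=\tO(m/z^2). \]

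The weights or the landmarks fail our assumptions with probability $O(n^{-4})$. A query always takes $\tO(m+nz^{92})=\tO(n^2)$ time, so this case contributes $o(1)$. The claim about end-point independent queries follows as in Theorem~\ref{T-many}.
\end{proof}

\section{Distance distributions and betweenness}\label{S-apps}

In this section distances refer to the original weights, and may be infinite. The \emph{distance distribution} gives, for each $x$, the fraction of ordered pairs at distance at most~$x$. When shortest paths are unique, the \emph{betweenness} of $v$ is the fraction of ordered pairs whose shortest path contains~$v$. The standard sampling methods estimate such quantities to within $\eta$ in $\tO(m/\eta^2)$ time \cite{Coh97,BP07,RK16}.

\begin{theorem}
Let $0<\eta<1$, and suppose that $k=\lceil2\eta^{-2}\ln n\rceil\le n$. In any graph, the whole distance distribution can be estimated to within an additive error of $\eta$, with probability $1-O(n^{-3})$, in expected time
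\[ \tO\bigl(\min\{\,m/\eta+n/\eta^2,\ \ m/\eta^{2-2\eps}\,\}\bigr). \]
If shortest paths are unique, the same holds for the betweenness of all the vertices.
\end{theorem}

\begin{proof}
Draw $k$ independent uniform pairs. Given the sources and the multiset of targets, the queries are end-point independent. Answer them by Theorem~\ref{T-many} or Theorem~\ref{T-sparse}, and report the empirical fractions. The Dvoretzky--Kiefer--Wolfowitz inequality \cite{Mas90} says that an empirical distribution function deviates anywhere by more than $\eta$ with probability at most $2e^{-2k\eta^2}\le2n^{-4}$. Hoeffding's inequality gives the same bound for the betweenness of each vertex.

It remains to count the sampled paths through each vertex. We discard the unreachable pairs and use the compact forms. The explicit parts are counted directly. For a part that leads from $s$ to $v$ in a tree $T_h$, we add $1$ at $s$ and subtract $1$ at $v$ in that tree, leaving $v$ itself to be counted with the explicit part. Subtree sums then give all the counts in $O(rn)$ time.
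\end{proof}

\section{Efficient inner products}\label{S-inner}

We now prove Theorem~\ref{T-inner}, using the construction of \cite{AV26}. The notation of this section is independent of Sections~\ref{S-prelim}--\ref{S-apps}. Write $z=2^e$, and set
\[ \kappa=70e,\qquad \tau=5e,\qquad L=13000\kappa. \]
The dimension is then $z^{140}=4^\kappa$, and $L=O(\log n)$.

\subsection{Sch\"onhage's identity}

Take seven \emph{left} variables $a_1,a_2,a_3,p_{11},p_{12},p_{21},p_{22}$, and seven \emph{right} variables $b_1,b_2,b_3$, $q_{11},q_{12},q_{21},q_{22}$. Extend $p$ and $q$ to $3\times3$ matrices. The third column of $p$ is zero, and its third row makes every column sum to zero. The third row of $q$ is zero, and its third column makes every row sum to zero. Let $\Sigma=\{0\}\cup\{1,2,3\}^2$. Define ten pairs of linear forms by
\[ f_{(i,j)}=a_i+p_{ij},\qquad g_{(i,j)}=b_j+q_{ij},\qquad f_0=-\textstyle\sum_i a_i,\qquad g_0=\textstyle\sum_j b_j. \]
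Then
\[ \sum_{\gamma\in\Sigma}f_\gamma g_\gamma=\sum_{i,j\le2}p_{ij}q_{ij}. \]
Indeed, the terms $a_ib_j$ cancel against $f_0g_0$, the mixed terms vanish because of the zero sums, and $p_{ij}q_{ij}=0$ if $i=3$ or $j=3$.

Name the variables on each side by their subscripts, the \emph{outer} symbols $1,2,3$ and the \emph{inner} symbols $11,12,21,22$. Let $\varphi(\gamma,u)$ and $\psi(\gamma,v)$ be the coefficients of symbol $u$ in $f_\gamma$ and of symbol $v$ in $g_\gamma$. They lie in $\{0,\pm1\}$, and they have two properties.
\begin{itemize}
\item[(S1)] The sum $\sum_\gamma\varphi(\gamma,u)\psi(\gamma,v)$ is $1$ if $u$ and $v$ are the same inner symbol, and is $0$ otherwise.
\item[(S2)] For outer $u$ and $v$, the product $\varphi((i,j),u)\,\psi((i,j),v)$ is $1$ if $(u,v)=(i,j)$, and is $0$ otherwise.
\end{itemize}

\subsection{Encoding blocks of vectors}

Let $R=\bigl\lfloor\binom{L}{\kappa}^{1/2}\bigr\rfloor$ and $N=R\cdot3^{L-\kappa}$. Then $N\le10^{L/2}\le k$. Split the vectors $\bx$, and separately the vectors $\by$, into blocks of size $N$, padding the last blocks with zero vectors. Within a block, name the vectors by pairs $(\lambda,I)$, where $1\le\lambda\le R$ and $I\in\{1,2,3\}^{L-\kappa}$. Name the $4^\kappa$ coordinates by strings of $\kappa$ inner symbols. Fix $R^2$ distinct sets $K(\lambda,\nu)\subseteq\{1,\dots,L\}$ of size $\kappa$, where $1\le\lambda,\nu\le R$.

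For a block of vectors $\bx$, we define an array $X$ indexed by strings $u$ of $L$ symbols. Suppose that the inner symbols of $u$ occupy exactly the positions $K(\lambda,\nu)$ and spell $H$, and that its outer symbols spell $I$. Then $X(u)=\bx_{\lambda,I}[H]$. All other entries of $X$ are zero. For a block of vectors $\by$ we define $Y$ in the same way, except that $Y(u)=\by_{\nu,I}[H]$. The \emph{encodings} of the blocks are the arrays indexed by $w\in\Sigma^L$ and given by
\[ \widehat X(w)=\sum_u X(u)\prod_{\ell=1}^L\varphi(w_\ell,u_\ell),\qquad
   \widehat Y(w)=\sum_v Y(v)\prod_{\ell=1}^L\psi(w_\ell,v_\ell). \]
By transforming one position at a time, we compute an encoding in $O(L\cdot10^L)$ time. There are $O(n/N)$ blocks, and
\[ 10^L/N\le(10/3)^L3^\kappa\le4^L=z^{1820000}\le k/z^{52}. \]
So all the encodings are computed in $\tO(kn/z^{52})$ time.

\subsection{Boxes}

Fix a block on each side. A \emph{box} is a string $\beta\in(\Sigma\cup\{*\})^L$ in which no $0$ comes after a~$*$. Its \emph{value} $\val(\beta)$ is the sum of $\widehat X(w)\widehat Y(w)$ over all $w\in\Sigma^L$ that agree with $\beta$ outside the stars. Values have $O(L)$ bits. If $\beta$ contains a star, then
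\begin{equation}\label{E-rec}
\val(\beta)=\sum_{\gamma\in\Sigma}\val(\beta^\gamma),
\end{equation}
where $\beta^\gamma$ is the box obtained by replacing the first star by $\gamma$.

\begin{lemma}\label{L-box}
Let $\beta$ have stars in the positions $K=K(\lambda,\nu)$, and the pairs $(I_1,J_1),(I_2,J_2),\dots$ in the other positions, in order. Then $\val(\beta)=\langle\bx_{\lambda,I},\by_{\nu,J}\rangle$.
\end{lemma}

\begin{proof}
Expanding the encodings gives
\[ \val(\beta)=\sum_{u,v}X(u)Y(v)\prod_{\ell\in K}\Bigl(\sum_{\gamma}\varphi(\gamma,u_\ell)\psi(\gamma,v_\ell)\Bigr)\prod_{\ell\notin K}\varphi(\beta_\ell,u_\ell)\psi(\beta_\ell,v_\ell). \]
Consider a non-zero term. By (S1), $u$ and $v$ spell the same string $H$ of inner symbols on $K$. Since $X(u)$ and $Y(v)$ are non-zero, $u$ and $v$ have exactly $\kappa$ inner symbols each, so all their other symbols are outer. By (S2), these spell $I$ and $J$. Each $H$ therefore contributes exactly $\bx_{\lambda,I}[H]\,\by_{\nu,J}[H]$.
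\end{proof}

Call a position of a box \emph{open} if it holds $0$ or $*$. A box is \emph{stored} if it has at most $\kappa-\tau$ open positions.

\begin{lemma}\label{L-stored}
For one pair of blocks, the values of all stored boxes can be computed from the encodings in $\tO(N^2/z^{52})$ time.
\end{lemma}

\begin{proof}
Let $M_o=\binom Lo9^{L-o}$. As the zeros precede the stars, there are $(o+1)M_o$ boxes with $o$ open positions. For $1\le o\le\kappa$,
\[ \frac{M_{o-1}}{M_o}=\frac{9o}{L-o+1}\le\frac{9}{12999}<\frac1{1444}. \]
Now $1444^5>2^{52}$, so $1444^\tau>z^{52}$. Also $M_\kappa\le4N^2$. Hence there are at most $4(\kappa+1)^2N^2/z^{52}$ stored boxes.

The value of a box without stars is a single product of entries of the encodings. If $\beta$ is stored and contains a star, then each $\beta^\gamma$ is stored and has fewer stars. So we can compute the values by \eqref{E-rec}, in increasing order of the number of stars, keeping them in a search tree.
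\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-inner}]
We compute all the encodings, and apply Lemma~\ref{L-stored} to each of the $O(kn/N^2)$ pairs of blocks. This takes $\tO(kn/z^{52})$ time.

To answer a query, we start from the box of Lemma~\ref{L-box} and apply \eqref{E-rec} recursively. We stop at a box that is stored or has no stars, and obtain its value in $\tO(1)$ time. A box becomes stored once $\tau$ of the $\kappa$ stars have been replaced by non-zero symbols. Filling the remaining stars with zeros therefore maps the leaves of the recursion injectively to strings in $\Sigma^\kappa$ with at most $\tau$ non-zero symbols. The number of such strings is
\[ \sum_{i\le\tau}\binom\kappa i9^i\le117^\tau\Bigl(1+\frac9{117}\Bigr)^\kappa=\Bigl(117^5\,(14/13)^{70}\Bigr)^e<z^{42}, \]
since $5\log_2 117+70\log_2(14/13)<41.9$.
\end{proof}

\section{Lower bound for dense graphs}\label{S-lower}

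We show that random queries can simulate a worst-case table of distances.

\begin{theorem}\label{T-lower}
Suppose that $2\le k\le n^2$, and that $k$ end-point independent queries can be answered in expected time $T\ge k$ on every graph with at most $4n$ vertices. Let $q=\lfloor\sqrt k\rfloor$. Then, in any such graph, all distances from $q$ given sources to $q$ given targets can be found in $O(T\log k)$ expected time. Consequently, a triangle in an $n$-vertex graph can be detected in $O\bigl((n^2+T)\,n\log k/\sqrt k\bigr)$ expected time.
\end{theorem}

\begin{proof}
List each source $q$ times and each target $q$ times, and pad both lists to length~$k$. Pair them at random and answer the queries. A given source is paired with no copy of a given target with probability at most $(1-q/k)^q\le e^{-1/4}$. Repeat until all $q^2$ pairs have been seen. The expected number of rounds is $O(\log k)$, and the first claim follows from Wald's identity.

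Now split the vertices of an $n$-vertex graph $H$ into $\lceil n/q\rceil$ sets of size at most $q$. For each set $A$, build a graph with four layers, which are copies of $A$, $V(H)$, $V(H)$ and~$A$. Join consecutive layers according to the edges of $H$. A vertex of $A$ lies on a triangle if and only if its copy in the first layer reaches its copy in the last. One table of distances decides this for all of $A$.
\end{proof}

Let $k=n^\gamma$ with $0<\gamma\le2$. On dense graphs, Theorem~\ref{T-many} takes $\tO(n^2\sqrt k)$ time. A bound of $O(n^2k^{1/2-\delta})$, with $0<\delta\le1/2$, would detect triangles in $\tO(n^{3-\gamma\delta})$ time. For \emph{combinatorial} algorithms, in the usual informal sense, this would refute the conjecture that Boolean matrix multiplication needs $n^{3-o(1)}$ time \cite{VW18}. The algorithm of Theorem~\ref{T-many} is combinatorial, so under this conjecture its exponent is optimal within that class.

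\begin{remark}\label{R-worst}
If an adversary chooses the pairing, the same layered graph with $|A|=k\le n$ shows that combinatorial algorithms need $n^{2-o(1)}k$ time, under the same conjecture. For sparse graphs, color coding reduces the detection of a directed cycle of any fixed length $\ell$ to $O(\log n)$ batches of $n$ queries in graphs with $O(m)$ edges. A worst-case version of Theorem~\ref{T-sparse} would thus detect such cycles in $\tO(m^{2-\eps})$ time for every $\ell$, contrary to the cycle hypothesis of Ancona \emph{et al.} \cite{AHRVW19}.
\end{remark}

\section{Concluding remarks and open problems}\label{S-concl}

Random targets make shortest path queries sublinear on every graph. Lazily consulted landmarks suffice when $m$ is polynomially larger than $n$. For sparser graphs we needed algebraic tools and many queries, and the saving that we obtained is small.

Can $k$ end-point independent queries be answered in $\tO(m\sqrt k)$ time at all densities? For $k=n$ and $m=O(n)$, this would extend the $\tO(\sqrt n)$ cost per query of Luby and Ragde from random complete graphs to all sparse graphs, in the amortized sense. Even a polynomial saving by combinatorial means would be interesting.

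Theorem~\ref{T-sparse} needs the sources in advance. If every vertex may be a source, its preprocessing is subquadratic on sparse graphs, but far from linear. We do not know whether almost linear preprocessing suffices for truly sublinear queries on such graphs.

\end{document}
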